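\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Exponents in a Progression of Powers]{On the Number of Exponents in an Arithmetic Progression of Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that a non-constant primitive arithmetic progression of perfect
  powers in which only $s$ different exponents occur has fewer than $(500s)^3$
  terms, however large the exponents are. We also show that, for $k$ beyond an
  absolute constant, $k$ consecutive terms of a non-constant progression include
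  fewer than $k^{0.9999}$ $n$-th powers, for every $n \ge 2$.
  We attach a Frey curve to four terms in symmetric position. It is
  supersingular at the good primes $\ell \equiv 3 \bmod 4$ that divide the
  common difference. A variant of Sturm's bound, with the square root of the
  level in place of the level, shows that these cannot include all the small
  primes in that class.
\end{abstract}

\maketitle


\section{Introduction}

By a theorem of Euler, a non-constant arithmetic progression of squares has at
most three terms. For $n \ge 3$, Darmon and Merel~\cite{DM} showed that three
distinct non-zero $n$-th powers are never in arithmetic progression. The problem
becomes harder when the exponent may change from term to term. Consider
a progression
\begin{equation}\label{eqn:ap}
  a + id = x_i^{n_i} \qquad (0 \le i < k)
\end{equation}
of integers, with $d \ne 0$, $x_i \in \Z$ and exponents $n_i$ in a finite
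set~$S$ of integers $\ge 2$. It is called {\em primitive} if $\gcd(a,d) = 1$.

Hajdu~\cite{Hajdu} bounded the length of a primitive progression by an
inexplicit constant~$C(S)$. Bruin, Gy\H{o}ry, Hajdu and Tengely~\cite{BGHT}
proved that, for given~$S$, only finitely many primitive progressions have
$k \ge 4$, and that none does when $S = \{2,3\}$. Hajdu and Tengely~\cite{HT}
obtained $k \le 6$ for $S = \{2,n\}$ and $k \le 4$ for $S = \{3,n\}$ and
$S = \{2,5\}$. Siksek and Stoll~\cite{SS} lowered the last bound to~$3$.

For general~$S$, one can colour each index by its exponent and combine the
theorems of Euler and of Darmon and Merel with that of van der Waerden. This
bounds $k$ in terms of~$\#S$, and the work of Kelley and Meka~\cite{KM} makes
the bound quasi-polynomial. Behrend's construction~\cite{Behrend} shows that the
absence of three-term progressions in the colour classes cannot give a
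polynomial bound. Our first result is a bound that is polynomial and explicit.

\begin{Theorem} \label{Thm1}
  Every primitive progression~\eqref{eqn:ap} satisfies
  \[ k < (500 \cdot \#S)^3 \,. \]
\end{Theorem}

Our second result makes no assumption on primitivity or on the remaining terms.
Bombieri, Granville and Pintz~\cite{BGP} saved a power of~$k$ in the number of
$n$-th powers among $k$ terms of a progression, for fixed~$n$. We make such a
saving uniform in~$n$.

\begin{Theorem} \label{Thm2}
  There is an effective absolute constant~$k_0$ with the following property.
  If $k \ge k_0$, $n \ge 2$ and $a, d \in \Z$ with $d \ne 0$, then fewer than
  $k^{1 - 1/10000}$ of the numbers $a, a+d, \dots, a+(k-1)d$ are $n$-th powers.
\end{Theorem}

Thus every progression~\eqref{eqn:ap}, primitive or not, has
$k < \max\{k_0, (\#S)^{10000}\}$. Here polynomial growth is the correct
behaviour. Given distinct primes $p_1, \dots, p_k$, the Chinese Remainder
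Theorem provides $g \ge 1$ such that $ig$ is a $p_i$-th power for each~$i$, so
$k = \#S$ occurs.

These results fall short of an absolute bound for primitive progressions.
Hajdu~\cite{Hajdu} deduced such a bound from the $abc$ conjecture, and proofs of
effective forms of Vojta's conjecture, which contains $abc$, were announced in
December 2026 (see the introduction of~\cite{Report}). We have not examined
these proofs and do not use them. If they are correct, they supersede
Thm.~\ref{Thm1} for large~$\#S$, leaving only its explicit numerical content,
and they should give Thm.~\ref{Thm2} with a better exponent.

We use the Frey curves that Bennett and Siksek~\cite{BS} attached to four terms
of a progression. Supersingular primes $\ell \equiv 3 \bmod 4$ also play a
central role in their paper, where the exponent has to be extremely large
compared with~$k$. The main new step here is Prop.~\ref{PropKey}, which holds
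for every prime exponent $p \ge 11$. Its proof applies the norm argument of
Sturm~\cite{Sturm} with information from all the cusps in an orbit. For
Thm.~\ref{Thm2} we borrow two more ideas. We treat small exponents by finding
many points on one curve, as in~\cite{BGP} and~\cite{Pratt}, and large exponents
by sieving the indices that share a newform, as in Xu~\cite{Xu}. The proof of
Thm.~\ref{Thm2} relies on a preprint of Yu, Yuan and Zhou~\cite{YYZ}. That of
Thm.~\ref{Thm1} uses only published results.

The curves are set up in Sect.~\ref{S:Curves}, and Sect.~\ref{S:Back} states
the general results we need. We prove Prop.~\ref{PropKey} in Sect.~\ref{S:Prime}
and deduce the theorems in Sect.~\ref{S:Count}. All implied constants are
absolute and effective.


\section{Construction of the Curves} \label{S:Curves}

Let $p$ be a prime, and let $A$ be the set of $i \in \{0, \dots, k-1\}$ for which
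$a + id$ is a $p$-th power~$x_i^p$. We look for symmetric quadruples in~$A$.

\begin{Lemma} \label{LemmaPar}
  Suppose that $\#A \ge k/t$, where $t \ge 1$ and $k \ge 32 t^2$. Then there are
  positive integers $u \le 4t$ and $v \le 64 t^2$ such that
  \begin{equation} \label{eqn:par}
    i,\ i+u,\ i+v,\ i+u+v \in A
  \end{equation}
  for at least $k/(2^{12} t^4)$ values of~$i$.
\end{Lemma}

\begin{proof}
  Since $k \ge 2t$, there are at least $k/(2t)$ gaps between consecutive
  elements of~$A$. Their sum is less than~$k$, so at least $k/(4t)$ of them are
  at most~$4t$. Some value $u \le 4t$ therefore occurs at least $k/(16t^2)$
  times. Now repeat the argument with $A \cap (A-u)$ and $16t^2$ in place of
  $A$ and~$t$.
\end{proof}

The case $u = v$ is allowed. For $i$ as in~\eqref{eqn:par}, put
$X = x_{i+u} x_{i+v}$ and $Y = x_i x_{i+u+v}$. Then $X^p - Y^p = uvd^2$. If $c$
denotes the squarefree part of~$uv$, this reads
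\begin{equation} \label{eqn:pp2}
  X^p - Y^p = c Z^2 \,,
\end{equation}
where $Z$ is a non-zero multiple of~$d$.

We call a solution of~\eqref{eqn:pp2} in non-zero integers {\em admissible} if
$p \ge 11$, $c$ is positive and squarefree, $\gcd(X,Y) = 1$, and $XY$ has a
prime divisor other than $2$ and~$p$. Note that $XY$ is then coprime to~$cZ$.
The Frey curve of an admissible solution is
\[ E : y^2 = x^3 + 2cZ x^2 + c X^p x \,. \]
With $\lambda = X^p/Y^p$, its invariants are
\begin{equation} \label{eqn:inv}
  \Delta = -64 c^3 X^{2p} Y^p, \quad c_4 = 16 c (X^p - 4Y^p), \quad
  j(E) = -64 \frac{(\lambda - 4)^3}{\lambda^2} \,.
\end{equation}
The curve has good reduction outside~$2cXY$. For an odd prime~$q$, we have the
following.
\begin{enumerate}
  \item[(E1)] If $q \mid XY$, then $q \nmid c_4$. So the reduction is
    multiplicative, the model is minimal, and $p \mid v_q(\Delta)$.
    In particular, $j(E) \notin \Z[1/p]$.
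  \item[(E2)] If $q \mid c$, then $v_q(\Delta) = 3$, and $E$ acquires good
    reduction over $\Q_q(c^{1/4})$, with model
    $y^2 = x^3 + 2c^{1/2} Z x^2 + X^p x$. So for $q \ne p$, inertia at~$q$ acts
    on~$E[p]$ through a cyclic subgroup of $\SL_2(\F_p)$ of order~$4$.
  \item[(E3)] If $q \mid Z$, $q \nmid c$ and $q \equiv 3 \bmod 4$, then the
    reduction is the elliptic curve $y^2 = x^3 + cX^p x$, and so $a_q(E) = 0$.
\end{enumerate}

For small~$p$ we need a second family of curves. Let
$0 = h_0 < h_1 < \dots < h_5$ be integers. Put $b = 5$ if $p \ne 5$ and $b = 4$
if $p = 5$, and let $C$ be the smooth projective curve given by
\begin{equation} \label{eqn:C}
  C : y^p = (1 + h_1 z) \cdots (1 + h_b z) \,.
\end{equation}
Its genus $g = (b-1)(p-1)/2$ satisfies $2 \le g \le p^2$. If $a + id \ne 0$ and
$i + h_0, \dots, i + h_5 \in A$, then $C$ has a rational point with
$z = d/(a+id)$.


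\section{Background on Modular Forms and Rational Points} \label{S:Back}

Fix a prime~$\fp$ of~$\bar\Q$ above~$p$. Congruences between Fourier
coefficients are taken modulo~$\fp$. We write $e(z) = \exp(2\pi i z)$, and
$\chi$ denotes the mod~$p$ cyclotomic character.


\subsection{The Image of Galois} \label{SS:Image}

Let $p \ge 11$, and let $E/\Q$ be an elliptic curve with a rational point of
order~$2$ and with $j(E) \notin \Z[1/p]$. Let $G$ be the image of its mod~$p$
representation~$\bar\rho$.

The group $G$ is not contained in a Borel subgroup, since there are no rational
cyclic isogenies of even degree greater than~$18$ \cite{Mazur,Kenku}. It is not
contained in the normaliser of a split Cartan subgroup, since this would force
complex multiplication \cite{BPR,BDMTV}. Nor is it contained in the normaliser
of a non-split Cartan subgroup, since together with the point of order~$2$ this
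would force $j(E) \in \Z[1/p]$ (\cite[Thm.~8.1]{DM}; see also~\cite{Lemos},
and~\cite{BDMTV} for $p = 13$).

By Dickson's classification, $G$ contains $\SL_2(\F_p)$ or has projective image
$A_4$, $S_4$ or~$A_5$. In each case its commutator subgroup~$G'$ is absolutely
irreducible and so spans the matrix algebra. Hence every coset of~$G'$ contains
an element of non-zero trace. As $G'$ is the image of the absolute Galois group
of~$\Q^{\mathrm{ab}}$, Chebotarev's theorem shows that {\em every coprime residue
class, to any modulus, contains infinitely many primes~$r$ with
$p \nmid a_r(E)$.}


\subsection{Modular Forms Modulo $p$} \label{SS:Modp}

Let $p \ge 5$. All our newforms have trivial character, and $\bar\rho_f$ denotes
the mod~$\fp$ representation of the newform~$f$.
\begin{enumerate}
  \item[(M1)] An odd irreducible two-dimensional mod~$p$
    representation~$\bar\rho$ whose determinant is a power of~$\chi$ arises from
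    a newform whose level is the prime-to-$p$ conductor $N(\bar\rho)$ and whose
    weight is the Serre weight of~$\bar\rho$ \cite{Serre,KW}. This weight is~$2$
    if $\det \bar\rho = \chi$ and $\bar\rho$ is finite at~$p$. In any case, some
    twist $\bar\rho \otimes \chi^j$ has Serre weight at most $p+1$
    \cite[\S2]{Serre}.
  \item[(M2)] The level of~$f$ is divisible by $N(\bar\rho_f)$. If $\bar\rho_f$
    is absolutely irreducible on a decomposition group at $q \ne p$, then the
    local component of~$f$ at~$q$ is supercuspidal. Both statements follow from
    local-global compatibility~\cite{Carayol}.
  \item[(M3)] If $f$ has weight~$2$ and level prime to~$p$, and
    $a_p(f) \not\equiv 0$, then $\bar\rho_f$ is reducible on a decomposition
    group at~$p$ \cite[Thm.~2.5]{Edixhoven}.
  \item[(M4)] If $f$ has weight~$w$ and level~$N$ prime to~$p$, then there is a
    newform~$f'$ of weight $w+p+1$ and level dividing~$N$ such that
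    $a_\ell(f') \equiv \ell a_\ell(f)$ for all primes $\ell \nmid N$, including
    $\ell = p$. One applies the operator~$\theta$ and then the lifting lemma
    \cite[Lemme~6.11]{DS}.
  \item[(M5)] If a cusp form~$H$ on a congruence subgroup has algebraic
    coefficients, then for $\gamma \in \SL_2(\Z)$ the coefficients of
    $H|\gamma$ lie in a number field and have bounded denominators
    \cite[Thm.~3.52 and \S6.2]{Shimura}.
  \item[(M6)] Suppose that a form of weight~$w$ on $\Gamma_0(L)$ has
    $\fp$-integral algebraic coefficients, not all $\equiv 0$. Then some
    coefficient of index at most $w \, (\SL_2(\Z) : \Gamma_0(L))/12$ is
    $\not\equiv 0$ \cite{Sturm}.
\end{enumerate}


\subsection{The Kirillov Model} \label{SS:Kir}

Let $f = \sum a_n e(nz)$ be a newform of weight~$w$ with local
components~$\pi_q$. We recall how to read off Fourier expansions from
the~$\pi_q$; see~\cite[Chapters 3 and~4]{Bump}. The Kirillov model realises
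$\pi_q$ on a space of locally constant functions on~$\Q_q^\times$ that contains
all those of compact support. The matrix
$\bigl(\begin{smallmatrix} y & x \\ 0 & 1 \end{smallmatrix}\bigr)$ sends
$\phi(\xi)$ to $\psi_q(x\xi) \phi(y\xi)$, where $\psi_q$ is the standard
additive character with kernel~$\Z_q$. The new vector $\phi_q^0$ takes the value
$a_{q^j} q^{-jw/2}$ where $v_q(\xi) = j \ge 0$, and vanishes elsewhere.

A vector $\Phi = \bigotimes \phi_q$, with $\phi_q = \phi_q^0$ for almost all~$q$,
gives a cusp form
\begin{equation} \label{eqn:kir}
  F_\Phi(z) = \sum_{\xi \in \Q,\ \xi > 0} \xi^{w/2}
              \Bigl(\prod_q \phi_q(\xi)\Bigr) e(\xi z) \,,
\end{equation}
and $F_\Phi|\gamma = F_{\gamma^{-1}\Phi}$ for $\gamma \in \SL_2(\Z)$.

Let $K(q)$ be the kernel of $\GL_2(\Z_q) \to \GL_2(\F_q)$, and let $U$ be the
group of upper unipotent matrices in $\GL_2(\Z_q)$. A supercuspidal
representation has no non-zero vector fixed by~$U K(q)$ \cite[\S14.3]{BH}.


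\subsection{The Number of Rational Points} \label{SS:Points}

Yu, Yuan and Zhou \cite[Thm.~1.3]{YYZ} prove that a curve $C/\Q$ of genus
$g \ge 2$ whose Jacobian~$J$ has rank~$r$ over~$\Q$ satisfies
\begin{equation} \label{eqn:yyz}
  \#C(\Q) \le 10^{13} g^8 \Bigl(1 + \frac{3 \log g}{g}\Bigr)^r
          \le 10^{13} g^{8 + 3r/g} \,.
\end{equation}
We combine this with a standard descent (compare~\cite{Schaefer}).

\begin{Lemma} \label{LemmaPoints}
  Let $C$ be the curve~\eqref{eqn:C}, and put
  $D = \prod_{0 \le i < j \le 5} (h_j - h_i)$. Then
  $\#C(\Q) \le 10^{13} p^{64} D^{12}$.
\end{Lemma}

\begin{proof}
  Let $K = \Q(\zeta)$, where $\zeta$ is a primitive $p$-th root of unity, and let
  $\Sigma$ be the set of primes of~$K$ dividing~$pD$. Then $J$ has good reduction
  outside~$\Sigma$ and an action of~$\Z[\zeta]$. The Galois group of $K/\Q$ acts
  semilinearly on the $K$-vector space $J(K) \otimes \Q$, which therefore has
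  dimension~$r$. The kernel of $1-\zeta$ on~$J$ is generated by differences of
  ramification points, so it is $(\Z/p\Z)^{b-1}$ with trivial Galois action.
  Descent by $1-\zeta$ gives
  \[ r \le \dim_{\F_p} J(K)/(1-\zeta)J(K) \le (b-1) \dim_{\F_p} K(\Sigma,p) \,, \]
  where $K(\Sigma,p) \subset K^\times/(K^\times)^p$ consists of the classes whose
  valuations outside~$\Sigma$ are divisible by~$p$.

  The units contribute at most $p-1$ to the last dimension. A prime $q \ne p$ has
  residue degree at least $\log p/\log q$ in~$K$, so
  $\#\Sigma \le 1 + (p-1) \log D/\log p$. There are at most
  $x^2 \zeta_K(2) \le 2^{p-1} x^2$ ideals of norm $\le x$. By Minkowski's bound
  the class number is thus at most $2^{p-1} p^{p-2} \le p^{2(p-1)}$, and the
  class group contributes at most $2(p-1)$. Altogether
  \[ \dim_{\F_p} K(\Sigma,p) \le (p-1) \Bigl(4 + \frac{\log D}{\log p}\Bigr) \,. \]
  Hence $3r/g \le 24 + 6 \log D/\log p$. Now use~\eqref{eqn:yyz} and $g \le p^2$.
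\end{proof}


\section{Finding a Small Prime} \label{S:Prime}

In this section we fix an admissible solution of~\eqref{eqn:pp2}. Let $\bar\rho$
be the mod~$p$ representation of its Frey curve, and let $m$ be the largest
divisor of~$c$ prime to~$2p$.

\begin{Lemma} \label{LemmaForm}
  There is a newform $f = \sum a_n e(nz)$ of weight~$w$ and level
  $2^\alpha m^2$, with $\alpha \le 8$, that has the following properties.
  \begin{enumerate}
    \item We have $wm \le 3c$. If $p \nmid c$, then $w = 2$ and
      $\bar\rho_f \cong \bar\rho$.
    \item If the prime $\ell \equiv 3 \bmod 4$ divides $cZ$ but not~$m$, then
      $a_\ell \equiv 0$.
    \item If the prime $q \equiv 3 \bmod 4$ divides~$m$, then $\pi_q$ is
      supercuspidal.
    \item Every coprime residue class contains a prime~$r$ with
      $a_r \not\equiv 0$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  By (E1), Sect.~\ref{SS:Image} applies to~$E$, so $\bar\rho$ is irreducible.
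  The conductor exponent of~$E$ at~$2$ is at most~$8$. Together with (E1) and
  (E2), this gives $N(\bar\rho) = 2^\alpha m^2$ with $\alpha \le 8$.

  If $p \nmid c$, then $\bar\rho$ is finite at~$p$, since $E$ has good reduction
  there or (E1) applies. We take the form of weight~$2$ given by (M1).
  If $p \mid c$, we apply (M1) to a twist of Serre weight at most $p+1$, and then
  apply (M4). We obtain a newform with $w \le 2p+2$ and $a_p \equiv 0$, whose
  level is still $N(\bar\rho)$ by (M2). In this case $m \le c/p$. This proves~(1).

  In both cases $\bar\rho_f \cong \bar\rho \otimes \chi^j$ for some~$j$. So (4)
  follows from Sect.~\ref{SS:Image}, and (2) follows from (E3) when $\ell \ne p$.
  The case $\ell = p \mid c$ of~(2) holds by construction. If
  $\ell = p \nmid c$, then $E$ has good supersingular reduction at~$p$ by (E3).
  Then $\bar\rho$ is absolutely irreducible on a decomposition group at~$p$, and
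  (M3) applies.

  Finally, let $q$ be as in~(3). By (E2), the image of inertia under~$\bar\rho$
  is generated by an element~$\tau$ with eigenvalues $\pm\sqrt{-1}$. Frobenius
  conjugates $\tau$ to $\tau^q = \tau^{-1}$ and so exchanges its two eigenlines.
  Now (3) follows from (M2).
\end{proof}

Let $Q$ be a squarefree positive integer prime to~$2c$, and put $L = 2^8 Q^2$.
Let $\varepsilon(n) = 1$ if $n \equiv 3 \bmod 4$ and $\gcd(n,Q) = 1$, and
$\varepsilon(n) = 0$ otherwise. This function is half the difference of two real
Dirichlet characters modulo~$4Q$. So $\sum \varepsilon(n) a_n e(nz)$ is a cusp
form on $\Gamma_0(Lm^2)$, and
\[ H(z) = \sum_{n \ge 1} \varepsilon(n)\, a_n\, e(nz/m) \]
is a cusp form of weight~$w$ on $\Gamma = \Gamma_0(L) \cap \Gamma(m)$. It is
non-zero by Lemma~\ref{LemmaForm}(4). Applying (M6) directly at level $Lm^2$
would cost a factor of at least~$m^2$. We save a factor~$m$ because all the
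translates of~$H$ under $\Gamma_0(L)$ have expansions of the same shape. Write
$n'$ for the largest divisor of~$n$ prime to~$m$.

\begin{Lemma} \label{LemmaCusps}
  For $\gamma \in \Gamma_0(L)$, we have
  \[ H|\gamma = \sum_{n \ge 1} \kappa_\gamma(n)\, \varepsilon(n)\, a_{n'}\, e(nz/m) \,, \]
  where $\kappa_\gamma(n)$ depends only on $\gamma$, on $n/n'$ and on
  $n' \bmod m$. Moreover $\kappa_\gamma(n) = 0$ if $n/n'$ has a prime factor
  $q \equiv 3 \bmod 4$.
\end{Lemma}

\begin{proof}
  Put $\phi_q(\xi) = \phi_q^0(m\xi)$ for $q \nmid 2Q$. For $q \mid Q$, let
  $\phi_q$ be the indicator function of~$\Z_q^\times$, and let $\phi_2$ be that
  of $m^{-1}(3 + 4\Z_2)$. Then $H = m^{w/2} F_\Phi$ by~\eqref{eqn:kir}, where
  $\Phi = \bigotimes \phi_q$.

  The form $H|\gamma$ depends only on $\gamma \bmod m$. Since $\gcd(L,m) = 1$, we
  may assume that $\gamma$ is congruent to the identity modulo as high a power
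  of~$L$ as we like. Then $\gamma$ fixes $\phi_q$ for all $q \nmid m$. Write
  $\phi'_q = \gamma^{-1} \phi_q$ for $q \mid m$.

  Let $q \mid m$. The new vector $\phi_q^0$ has level~$q^2$, so its translate
  $\phi_q$ by $\bigl(\begin{smallmatrix} m & 0 \\ 0 & 1 \end{smallmatrix}\bigr)$
  is fixed by~$K(q)$. As $K(q)$ is normal in $\GL_2(\Z_q)$, it also
  fixes~$\phi'_q$. Hence $\phi'_q$ is supported on $q^{-1}\Z_q$ and is constant
  on cosets of $1 + q\Z_q$. So~\eqref{eqn:kir} gives the stated expansion, with
  \[ \kappa_\gamma(n) = (n/n')^{w/2} \prod_{q \mid m} \phi'_q(n/m) \,. \]

  The average of $\phi'_q$ over~$U$ is the product of $\phi'_q$ with the
  indicator function of~$\Z_q$, and it is fixed by~$U K(q)$. If
  $q \equiv 3 \bmod 4$, it must vanish, by Lemma~\ref{LemmaForm}(3). Thus
  $\phi'_q(n/m) = 0$ whenever $q \mid n$.
\end{proof}

\begin{Proposition} \label{PropKey}
  Let $X^p - Y^p = cZ^2$ be an admissible solution, and let $Q$ be a squarefree
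  positive integer prime to~$2c$. Then there is a prime $\ell \equiv 3 \bmod 4$
  with $\ell \le 96\, c\, Q^3$ and $\ell \nmid cQZ$.
\end{Proposition}

\begin{proof}
  Put $T = 96\, c\, Q^3$ and suppose that there is no such prime. Let
  $\gamma \in \Gamma_0(L)$. By (M5), some multiple
  $H_\gamma = \sum b_n e(nz/m)$ of $H|\gamma$ has $\fp$-integral coefficients
  that are not all $\equiv 0$. We claim that $b_n \equiv 0$ for $n \le T$.

  We may assume that $b_n \ne 0$. By Lemma~\ref{LemmaCusps}, we then have
  $\varepsilon(n) = 1$ and $n/n' \equiv 1 \bmod 4$. So $n' \equiv 3 \bmod 4$, and
  some prime $\ell \equiv 3 \bmod 4$ divides $n'$ to an odd power. This prime is
  at most~$T$ and does not divide~$mQ$, so it divides~$cZ$. By
  Lemma~\ref{LemmaForm}(2), $a_\ell \equiv 0$. The recursion
  $a_{\ell^{j+2}} = a_\ell a_{\ell^{j+1}} - \ell^{w-1} a_{\ell^j}$ and
  multiplicativity give $a_{n'} \equiv 0$. By Lemma~\ref{LemmaForm}(4), there is
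  a prime $r \equiv n' \bmod 4Qm$ with $a_r \not\equiv 0$. Put $n_1 = rn/n'$.
  The functions $\kappa_\gamma$ and $\varepsilon$ take the same values at $n_1$
  as at~$n$, so
  \[ b_n = b_{n_1} \frac{a_{n'}}{a_r} \equiv 0 \,. \]
  This proves the claim.

  Now multiply the forms $H_\gamma$ over representatives of the $\nu$ cosets
  of~$\Gamma$ in~$\Gamma_0(L)$. The product is a form of weight~$w\nu$
  on~$\Gamma_0(L)$ with $\fp$-integral coefficients. Its reduction is a product
  of non-zero power series in $e(z/m)$, so it is non-zero. By the claim, its
  order in~$e(z)$ exceeds $\nu T/m$. On the other hand, $\Gamma_0(L)$ has index
  $384\, Q^2 \prod_{q \mid Q} (1 + 1/q) \le 384\, Q^3$. By (M6) and
  Lemma~\ref{LemmaForm}(1), the order is therefore at most
  \[ 32\, w \nu Q^3 \le 96\, c \nu Q^3/m = \nu T/m \,, \]
  a contradiction.
\end{proof}


\section{Counting the Powers} \label{S:Count}

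We return to the notation of Sect.~\ref{S:Curves}. When every term is a perfect
power, all small primes divide~$d$, and we can apply Prop.~\ref{PropKey} with
$Q = 1$.

\begin{Proposition} \label{PropPrim}
  Let $p \ge 11$ be prime. Fewer than $37 k^{2/3}$ terms of a primitive
  progression~\eqref{eqn:ap} are $p$-th powers.
\end{Proposition}

\begin{proof}
  Suppose that $\#A \ge 37 k^{2/3}$, so that $k \ge 37^3$. Let $\ell \le k/2$ be
  prime. If $\ell \nmid d$, then $\ell$ divides two terms $a+id$ and
  $a+(i+\ell)d$. Both are perfect powers, so $\ell^2$ divides their
  difference~$\ell d$, which is absurd. Hence $d$ is divisible by every prime
  $\ell \le k/2$.

  In particular, the terms are odd and at most one of them is~$\pm 1$. Suppose
  that a prime~$q$ divides $x_i$ and~$x_j$ for distinct $i,j \in A$. Then
  $q \nmid d$, so $q > k/2$ and $q^p \mid i-j$, which is impossible. So the
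  $x_i$ with $i \in A$ are pairwise coprime.

  Lemma~\ref{LemmaPar} with $t = k^{1/3}/37$ gives a quadruple~\eqref{eqn:par}
  with
  \[ c \le uv \le 256\, k/37^3 < k/192 \,. \]
  It contains at least three distinct indices, so $XY$ has at least two odd
  prime divisors. The resulting solution of~\eqref{eqn:pp2} is thus admissible.
  Prop.~\ref{PropKey} gives a prime $\ell \le 96c < k/2$ that does not
  divide~$Z$. This contradicts $\ell \mid d$ and $d \mid Z$.
\end{proof}

In a general progression, some small primes may fail to divide~$d$. When $p$ is
large, we show that their product is small enough to be absorbed in~$Q$.

\begin{Proposition} \label{PropLarge}
  Let $k$ be sufficiently large and put $t = k^{1/10000}$. If $\gcd(a,d) = 1$ and
  $\#A \ge k/t$, then $p \le t^{133}$.
\end{Proposition}

\begin{proof}
  Suppose that $p > t^{133}$. Then $2^p > k$, so the $x_i$ with $i \in A$ are
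  pairwise coprime, as above. None of them is zero, since $\#A > 3$. At most four
  of them have no prime divisor outside $\{2,p\}$. By Lemma~\ref{LemmaPar}, there
  are $u$ and~$v$ with $uv \ll t^3$ for which $\gg k/t^4$ indices~$i$ give
  admissible solutions. All these solutions have the same~$c$, and $p \nmid c$.
  Let $E_i$ be their Frey curves.

  The number of newforms of weight~$2$ and level dividing $2^8 c^2$ is
  $\ll c^3 \ll t^9$. By Lemma~\ref{LemmaForm}(1), there is a set~$B$ of these
  indices with
  \begin{equation} \label{eqn:B}
    \#B \gg k/t^{13}
  \end{equation}
  such that the representations $E_i[p]$ for $i \in B$ are all isomorphic.

  Let $\ell_0 > 16$ be a large absolute constant. Let $\mathcal P$ be the set of
  primes $\ell \nmid uvd$ with $\ell_0 < \ell \le t^{133}$. We claim that $B$
  meets at most $\ell^{2/3}$ residue classes modulo each $\ell \in \mathcal P$.
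  At most four classes have $\ell \mid XY$. For $i \in B$ outside them, $E_i$ has
  good reduction at~$\ell$. The traces $a_\ell(E_i)$ are congruent modulo~$p$,
  and so they are equal, because $4\sqrt{\ell} < \ell < p$. The number of
  elliptic curves over~$\F_\ell$ with a given trace, up to isomorphism, is
  $\ll \ell^{1/2} (\log \ell)^2$ \cite[Prop.~1.9]{Lenstra}. By~\eqref{eqn:inv},
  each $j$-invariant comes from at most three values of~$\lambda$. Since
  \[ \lambda = 1 + \frac{uv}{x(x+u+v)} \qquad \text{with } x = \frac{a}{d} + i \,, \]
  each value of~$\lambda$ comes from at most two classes of~$i$. The claim
  follows.

  Let $R \le k$ be a product of distinct primes in~$\mathcal P$. By the claim,
  $\#B \le 2k R^{-1/3}$, and~\eqref{eqn:B} gives $R \ll t^{39}$. So no such
  product lies in the interval $(t^{40}, t^{173}]$. Multiplying the primes
  in~$\mathcal P$ together one at a time, we see that their full product~$R_0$ is
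  at most~$t^{40}$.

  Let $Q$ be the product of the primes not dividing~$2c$ that divide $uvR_0$ or
  are at most~$\ell_0$. Then $Q \ll t^{43}$. Apply Prop.~\ref{PropKey} to the
  solution given by any $i \in B$. We obtain an odd prime $\ell \ll t^{132}$ that
  does not divide~$cQd$. This prime lies in~$\mathcal P$ but does not
  divide~$R_0$, a contradiction.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Thm.~\ref{Thm1}]
  Put $s = \#S$ and suppose that $k \ge (500s)^3$. Replacing each exponent by one
  of its prime factors, we may assume that the exponents are primes, at most $s$
  in number. As in the proof of Prop.~\ref{PropPrim}, $d$ is even, so no term is
  zero.

  We first count the terms with exponent at most~$7$. Among $51$ consecutive
  terms of a non-constant progression, at most $11$ are squares~\cite{GJX}.
  By~\cite{DM}, the indices with a given odd exponent contain no three-term
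  progression. A set with this property contains at most $32$ of any $136$
  consecutive integers~\cite{GGK}. Since $408 = 8 \cdot 51 = 3 \cdot 136$, at most
  $8 \cdot 11 + 3 \cdot 3 \cdot 32 = 376$ of any $408$ consecutive terms have
  exponent $2$, $3$, $5$ or~$7$.

  So at least $32 \lfloor k/408 \rfloor \ge k/13$ terms have exponent at
  least~$11$. By Prop.~\ref{PropPrim}, we get $k/13 < 37 s k^{2/3}$. This means
  $k < (481 s)^3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{Thm2}]
  It is enough to treat a prime exponent~$p$. Put $t = k^{1/10000}$ and suppose
  that $\#A \ge k/t$, with $k$ large. Pass to the progression that starts at the
  first of our $p$-th powers and whose step is $d$ times the greatest common
  divisor of the differences of elements of~$A$. Its first $k$ terms include all
  our $p$-th powers. The greatest common divisor of its terms equals that of
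  these powers, so it is itself a $p$-th power. After dividing by it, we may
  assume that $\gcd(a,d) = 1$. Then $p \le t^{133}$ by Prop.~\ref{PropLarge}.

  Consider the $\#A - 5$ sextuples of consecutive elements of~$A$. Their
  diameters add up to less than~$5k$, so at least $k/(2t) - 5$ of them have
  diameter at most~$10t$. There are at most $(10t)^5$ possible shapes. So there
  are $0 = h_0 < \dots < h_5 \le 10t$ such that $i + h_0, \dots, i + h_5 \in A$
  for $\gg k/t^6$ values of~$i$. With at most one exception, these give distinct
  rational points on the curve~\eqref{eqn:C}. In Lemma~\ref{LemmaPoints} we have
  $D \ll t^{15}$, and therefore
  \[ k \ll t^6 \cdot p^{64} D^{12} \ll t^{6 + 64 \cdot 133 + 180} = t^{8698} \,. \]
  Since $k = t^{10000}$, this bounds~$k$.
\end{proof}


\begin{thebibliography}{99}

\bibitem{BDMTV} J.~Balakrishnan, N.~Dogra, J.S.~M\"uller, J.~Tuitman and J.~Vonk,
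  {\em Explicit Chabauty--Kim for the split Cartan modular curve of level~13},
  Ann. of Math. {\bf 189} (2019), 885--944.

\bibitem{Behrend} F.A.~Behrend,
  {\em On sets of integers which contain no three terms in arithmetical progression},
  Proc. Nat. Acad. Sci. USA {\bf 32} (1946), 331--332.

\bibitem{BS} M.A.~Bennett and S.~Siksek,
  {\em A conjecture of Erd\H{o}s, supersingular primes and short character sums},
  Ann. of Math. {\bf 191} (2020), 355--392.

\bibitem{BPR} Yu.~Bilu, P.~Parent and M.~Rebolledo,
  {\em Rational points on $X_0^+(p^r)$},
  Ann. Inst. Fourier {\bf 63} (2013), 957--984.

\bibitem{BGP} E.~Bombieri, A.~Granville and J.~Pintz,
  {\em Squares in arithmetic progressions},
  Duke Math. J. {\bf 66} (1992), 369--385.

\bibitem{BGHT} N.~Bruin, K.~Gy\H{o}ry, L.~Hajdu and Sz.~Tengely,
  {\em Arithmetic progressions consisting of unlike powers},
  Indag. Math. {\bf 17} (2006), 539--555.

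\bibitem{Bump} D.~Bump, {\em Automorphic forms and representations},
  Cambridge University Press, 1997.

\bibitem{BH} C.J.~Bushnell and G.~Henniart,
  {\em The local Langlands conjecture for $\GL(2)$}, Springer, 2006.

\bibitem{Carayol} H.~Carayol,
  {\em Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert},
  Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 409--468.

\bibitem{DM} H.~Darmon and L.~Merel,
  {\em Winding quotients and some variants of Fermat's Last Theorem},
  J. reine angew. Math. {\bf 490} (1997), 81--100.

\bibitem{DS} P.~Deligne and J.-P.~Serre, {\em Formes modulaires de poids~1},
  Ann. Sci. \'Ecole Norm. Sup. {\bf 7} (1974), 507--530.

\bibitem{Edixhoven} B.~Edixhoven,
  {\em The weight in Serre's conjectures on modular forms},
  Invent. Math. {\bf 109} (1992), 563--594.

\bibitem{GGK} W.~Gasarch, J.~Glenn and C.P.~Kruskal,
  {\em Finding large 3-free sets I: the small $n$ case},
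  J. Comput. System Sci. {\bf 74} (2008), 628--655.

\bibitem{GJX} E.~Gonz\'alez-Jim\'enez and X.~Xarles,
  {\em On a conjecture of Rudin on squares in arithmetic progressions},
  LMS J. Comput. Math. {\bf 17} (2014), 58--76.

\bibitem{Hajdu} L.~Hajdu,
  {\em Perfect powers in arithmetic progression. A note on the inhomogeneous case},
  Acta Arith. {\bf 113} (2004), 343--349.

\bibitem{HT} L.~Hajdu and Sz.~Tengely,
  {\em Arithmetic progressions of squares, cubes and $n$-th powers},
  Funct. Approx. Comment. Math. {\bf 41} (2009), 129--138.

\bibitem{KM} Z.~Kelley and R.~Meka, {\em Strong bounds for 3-progressions},
  Proc. 64th IEEE FOCS (2023), 933--973.

\bibitem{Kenku} M.A.~Kenku,
  {\em On the number of $\Q$-isomorphism classes of elliptic curves in each $\Q$-isogeny class},
  J. Number Theory {\bf 15} (1982), 199--202.

\bibitem{KW} C.~Khare and J.-P.~Wintenberger,
  {\em Serre's modularity conjecture I, II},
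  Invent. Math. {\bf 178} (2009), 485--504, 505--586.

\bibitem{Lemos} P.~Lemos,
  {\em Serre's uniformity conjecture for elliptic curves with rational cyclic isogenies},
  Trans. Amer. Math. Soc. {\bf 371} (2019), 137--146.

\bibitem{Lenstra} H.W.~Lenstra, Jr., {\em Factoring integers with elliptic curves},
  Ann. of Math. {\bf 126} (1987), 649--673.

\bibitem{Mazur} B.~Mazur, {\em Rational isogenies of prime degree},
  Invent. Math. {\bf 44} (1978), 129--162.

\bibitem{Pratt} K.~Pratt,
  {\em Perfect powers with small exponents from products of terms in progression},
  arXiv:2611.33008.

\bibitem{Schaefer} E.F.~Schaefer,
  {\em Computing a Selmer group of a Jacobian using functions on the curve},
  Math. Ann. {\bf 310} (1998), 447--471.

\bibitem{Serre} J.-P.~Serre,
  {\em Sur les repr\'esentations modulaires de degr\'e~2 de $\mathrm{Gal}(\bar\Q/\Q)$},
  Duke Math. J. {\bf 54} (1987), 179--230.

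\bibitem{Shimura} G.~Shimura,
  {\em Introduction to the arithmetic theory of automorphic functions},
  Princeton University Press, 1971.

\bibitem{SS} S.~Siksek and M.~Stoll, {\em On a problem of Hajdu and Tengely},
  Algorithmic Number Theory (ANTS-IX), Lecture Notes in Comput. Sci. {\bf 6197},
  Springer, 2010, 316--330.

\bibitem{Sturm} J.~Sturm, {\em On the congruence of modular forms},
  Lecture Notes in Math. {\bf 1240}, Springer, 1987, 275--280.

\bibitem{Xu} S.~Xu,
  {\em A conjecture of Erd\H{o}s on products of terms in arithmetic progression},
  arXiv:2612.26206.

\bibitem{YYZ} J.~Yu, X.~Yuan and S.~Zhou,
  {\em Quantitativity on the number of rational points in the Mordell conjecture},
  arXiv:2602.01820.

\bibitem{Report}
  {\em A classical proof of Vojta's conjecture for blowups of abelian surfaces and
  Silverman's GCD conjecture for elliptic divisibility sequences},
  arXiv:2612.27652.

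\end{thebibliography}

\end{document}
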